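\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\proof{\noindent {\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\val}{val}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{proposition}[theorem]{PROPOSITION}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{Globally Rigid Block and Hole Frameworks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finbow-Singh and Whiteley proved that generic rigidity passes from a base block and hole polyhedron to its expansions. We determine exactly when such a polyhedron, with any number of blocks and holes, has the stronger property of generic global rigidity. The criterion needs neither a base nor a sphere. A graph on at least five vertices is generically globally rigid in $3$-space if and only if it is $4$-connected, is not $K_{5,5}$, and has no tight cover by bodies. In particular, $K_{5,5}$ is the only $5$-connected redundantly rigid graph which is not globally rigid.
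\end{abstract}

\section{Introduction}

A framework is globally rigid if its bar lengths determine it up to congruence. In the plane, Jackson and Jord\'an \cite{JJ} showed that Hendrickson's necessary conditions \cite{He} characterize the generically globally rigid graphs. In $3$-space these conditions are not sufficient, as $K_{5,5}$ \cite{Co91} and a ring of six hinged bodies \cite{JKT} show, and a combinatorial characterization has been an open problem.

Block and hole polyhedra are triangulated spheres in which some discs are removed and others are replaced by rigid blocks. The main theorem of Finbow-Singh and Whiteley \cite{FW} says that if a base polyhedron is generically rigid for all triangulations of its surface faces, then so are its expansions. They also ask about global rigidity.

The rigidity question has since been settled. Polyhedra with one block were treated by Cruickshank, Kitson and Power \cite{CKP} and by Jord\'an \cite{Jo}. A recent preprint \cite{Gr} proves Graver's maximality conjecture, so that the rank formula of Clinch, Jackson and Tanigawa \cite{CJT} applies to every graph. Less is known about global rigidity. Jord\'an and Tanigawa \cite{JT} treated braced triangulations, which have no holes. Jackson, Jord\'an and Vill\'anyi \cite{JJV} gave sufficient conditions for graphs covered by cliques, and Cruickshank \cite{Cr} proved that nontrivial vertex splits preserve global rigidity.

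We give a necessary and sufficient condition for all graphs (Theorem~\ref{main}), and hence for all block and hole polyhedra. It rests on a description of stresses: once every determined distance has been added as an edge, each stress is a sum of stresses on copies of $K_5$ and $K_{5,5}$. We study a smallest circuit for which this fails, as follows:
\begin{enumerate}
\item[(i)] show that it is rigid and has at least ten vertices of valence five;
\item[(ii)] classify the motions of their neighbours into three types, and exclude two;
\item[(iii)] replace vertices of valence five by copies of one another, until almost all lie in implied copies of $K_{5,4}$;
\item[(iv)] show that the valences near these copies are then too large.
\end{enumerate}
Sections 3 and 4 prepare these steps and Section 5 carries them out. Section 6 returns to polyhedra, and includes the global form of the expansion theorem of \cite{FW}. The proof depends on \cite{Gr}, through the statement of Theorem~\ref{dress} only.

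\section{Basic Vocabulary and Concepts}

\subsection{Generic rigidity and global rigidity}

Throughout, $G=(V,E)$ is a simple graph, $p$ is a generic configuration in $\R^3$, and $r(G)$ is the rank of the rigidity matrix. For a pair $h=ij$ put $\ell_h=|p_i-p_j|^2$, and let $k(G)=\Q(\ell_e:e\in E)$.

The pair $h$ is {\it linked} if $r(G+h)=r(G)$, that is, if $\ell_h$ is algebraic over $k(G)$. It is {\it determined} if $\ell_h\in k(G)$. A set is linked if all its pairs are. Adding all linked pairs gives the {\it closed} graph $\cl(G)$, and adding all determined pairs gives the {\it saturated} graph $\sat(G)$. Both properties pass to induced subgraphs. A {\it conjugate} of $p$ is its image under an automorphism of $\C$ fixing $k(G)$. A pair is determined exactly when it has the same length in all conjugates.

A {\it stress} is a symmetric matrix $\Omega$ which vanishes on non-adjacent pairs and annihilates the constants and the coordinates of $p$. Let $K(G)$ be the common kernel of all stresses.

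\begin{theorem}\label{known}
Let $G$ have at least five vertices.
\begin{enumerate}
\item[(a)] {\rm \cite{He}} If $G$ is globally rigid, it is $4$-connected and redundantly rigid.
\item[(b)] {\rm \cite{Co05,GHT,GT}} $G$ is globally rigid $\iff \dim K(G)=4\iff\sat(G)$ is complete.
\item[(c)] {\rm \cite{Co05,GHT}} Conjugates of $p$ have the same stresses as $p$. The squared edge lengths of the frameworks with coordinates in $K(G)$ form a Zariski dense subset of a linear space.
\item[(d)] {\rm \cite{JV}} Let $G[U]$ be rigid, and let $a,b\in U$ be joined by a path with no interior vertex in $U$. If $G+ab$ is globally rigid, so is $G$.
\end{enumerate}
\end{theorem}

Every stress satisfies
\begin{equation}\label{sq}
\textstyle\sum_j\Omega_{aj}\ell_{aj}=(\Omega|p|^2)_a .
\end{equation}
So for a conjugate $q$, the coordinates of $q$ and the function $|p|^2-|q|^2$ lie in $K(G)\otimes\C$. Over $\C$, $|x|^2$ means $x\cdot x$.

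\subsection{Covers}

A {\it cover} is a family $\X$, possibly empty, of sets of at least five vertices, any two sharing at most two vertices. A {\it hinge} is a pair $h$ lying in $d(h)\ge2$ members. An edge lying in no member is {\it free}. The cover is {\it shellable} if it can be ordered so that each member contains at most four pairs which lie in earlier members. Put
$$\val(G,\X)=\#\{\mbox{free edges of }G\}+\sum_{X\in\X}(3|X|-6)-\sum_{\text{hinges }h}(d(h)-1).$$

\begin{definition}
{\rm A cover $\X$ is {\it tight} for $G$ if it is shellable, $V\notin\X$, and $\val(G,\X)\le3|V|-6$.}
\end{definition}

If the members are cliques of $G$, with stress spaces $S_X$, then
\begin{equation}\label{val}
\textstyle\val(G,\X)=|E|-\sum_X\dim S_X .
\end{equation}
For a shellable cover the $S_X$ are independent, since four edges support no stress. The {\it clusters} of a graph are its maximal cliques with at least five vertices.

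\begin{theorem}[Rank Formula \cite{CJT,Gr}]\label{dress}
The clusters of a closed graph $G$ form a shellable cover $\X$, and $r(G)=\val(G,\X)$.
\end{theorem}

Call $G$ {\it clustered} if its clusters form a cover $\X$ and, in every induced subgraph, the stresses of copies of $K_5$ span all stresses. Closed graphs are clustered. By (\ref{val}), a clustered graph has $\val(G,\X)\le r(G)\le3|V|-6$.

Suppose $y$ lies in $k\ge1$ clusters of a clustered graph, and put $s=\sum_{h\ni y}(d(h)-1)$. Their union $U$ has $1+\sum(|X|-1)-s$ vertices, and they are the clusters of $G[U]$. The last inequality for $G[U]$ gives
\begin{equation}\label{cone}
2s\le3k-3 .
\end{equation}
Put $c_0=0$ and $c_k=\lceil(3k+3)/2\rceil$, so that $c_1,\dots,c_4=3,5,6,8$.

\begin{lemma}\label{valence}
{\rm(a)} The free edges of $\cl(H)$ belong to $H$. If $y$ lies on $f$ free edges and $k$ clusters of $\cl(H)$, then $\deg_H(y)\ge r(H)-r(H-y)\ge f+c_k$.

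{\rm(b)} Let $y$ have valence $d\le5$ in a circuit $C$. Then $N(y)$ is linked in $C$, and has $d-4$ internal degrees of freedom in $C-y$. If $d=5$, no four neighbours of $y$ are linked in $C-y$.
\end{lemma}

\proof Free edges carry no stress. Deleting $y$ from $\cl(H)$ removes $f+\sum(|X|-1)-s$ edges and at most $\sum(|X|-4)$ dimensions of stress. So the rank falls by at least $f+3k-s$, and (a) follows from (\ref{cone}). In (b), $r(C)-r(C-y)=d-1\le4$ and no edge of $C$ is free, so $k=1$. Four linked neighbours would make the remaining edge at $y$ unnecessary for a stress. \qed

\subsection{Flexes as linear forms}

We also write $p_i$ for $(p_i,1)\in\R^4$, and identify a velocity $u_i$ with the linear form $x\mapsto u_i\cdot(x-p_i)$. Thus $u_i(p_i)=0$. The {\it strain} of a pair is
$$E_{ij}(u)=u_i(p_j)+u_j(p_i)=-\tfrac12\,d\ell_{ij}(u).$$
Let $F(H)$ be the space of infinitesimal flexes of $H$ modulo trivial motions.

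On any four vertices, $u_i=B(p_i,\cdot)$ for a unique bilinear form $B$. A vertex $t$ has zero strain to all four exactly when $u_t=-B(\cdot,p_t)$. Vertices of both kinds lie on the quadric $A(x)=B(x,x)=0$, and the motion is trivial on them exactly when $A=0$. A vertex of both kinds at once is a singular point of $A$.

For a five-set $N$, let $\lambda$ be the dependency $\sum\lambda_ip_i=0$. One form $B$ serves for all of $N$ exactly when $L_u=\sum\lambda_iu_i$ is zero. Now $L_u$ vanishes at every common neighbour of $N$. This recovers facts from \cite{BR,Wh}: $K_{5,4}$ has a single flex, whose quadric is the smooth quadric through its nine points, and this flex strains every pair on either side. The graph $K_{5,5}$ is a rigid circuit.

Choose linear forms $\mu_i$ with $\sum\mu_i(x)p_i=x$. A motion of $N$ extends to a new vertex at $x$, joined to $N$, exactly when
\begin{equation}\label{LQ}
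L_u(x)=0,\qquad Q_u(x)=\textstyle\sum\mu_i(x)u_i(x)=0 .
\end{equation}
For a four-set the condition is $A(x)=0$. In both cases only trivial motions extend for all $x$.

A statement at one generic $p$ holds at all of them, so we may vary a vertex or differentiate an identity. We also use two elementary remarks.
\begin{enumerate}
\item[(R1)] If two linear maps take linearly dependent values at every point, then they are linearly dependent or their images lie in a common line.
\item[(R2)] Suppose $E_{1j}=\kappa E_{2j}$ on the tangent spaces of a manifold of configurations, for a set of indices $j$ such that the $E_{2j}$ span at least two dimensions. Then $d\kappa\wedge d\ell_{2j}=0$ for each $j$, so $d\kappa=0$.
\end{enumerate}

\section{Vertices of Valence Four and Five}

Let $N$ be a set of four or five points, with vector of squared distances $g$. Put
$$Y(g)=\{(|x-p_i|^2)_{i\in N}:x\in\C^3\}.$$
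This irreducible threefold determines $g$, because its section by the $i$th coordinate hyperplane is singular only at the image of $p_i$. The next lemma is a form of the $1$-extension argument in \cite{JJS}.

\begin{lemma}\label{four}
If four neighbours of $v$ are linked in $G-v$, their pairs are determined in $G$.
\end{lemma}

\proof Their vector $g$, and any conjugate $g'$, are defined over the algebraic closure of $k(G-v)$. The four lengths at $v$ are a generic point of $Y(g)$ over this field, and lie on $Y(g')$. So $Y(g)=Y(g')$ and $g=g'$. \qed

\begin{definition}
{\rm Let $N$ be a five-set which is not linked in $H$. It is {\it affine} if $L_u=0$ for all $u\in F(H)$. It is {\it pinned} if it can be labelled so that the bar $12$ and the triangle $345$ are linked, and there is a function $\kappa\ne0$ of $p$ with
$$E_{1j}=\kappa E_{2j}\quad(j=3,4,5),\qquad d\kappa=0\qquad\mbox{on }F(H).$$
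In either case we say that $N$ is {\it folding}.}
\end{definition}

The set $N$ is affine exactly when $\lambda$ and $\sum\lambda_i|p_i|^2$ are constant during motions, for a fixed normalization of $\lambda$. Suppose it is affine with one degree of freedom. If $A$ is reducible, it is a pair of planes, one of which contains three of the points. Then $N$ is pinned, with $\kappa=-\lambda_2/\lambda_1$. If $A$ is irreducible we call $N$ {\it quadric}.

When $N$ is pinned, hold the triangle fixed and write
$$|x-p_1|^2-\kappa|x-p_2|^2=(1-\kappa)|x|^2-2x\cdot w+c .$$
Its values at $p_3,p_4,p_5$ are constant during a motion, as is $|w|^2-(1-\kappa)c=\kappa\ell_{12}$. This leaves finitely many possibilities for $(w,c)$. So the whole function is constant, and $u_1=\kappa u_2$.

\begin{lemma}\label{types}
Let $v$ have valence five in a circuit $C$, and suppose some pair in $N=N(v)$ is not determined. Then either $N$ is folding in $C-v$, or else the conjugates of $p$ give exactly two distance vectors on $N$, and these agree on a triangle. In the second case we call $N$ {\rm hinged}.
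\end{lemma}

\proof Let $k$ be the algebraic closure of $k(C-v)$, and let $z$ be the vector of squared lengths at $v$. Let $q$ be a conjugate with distance vector $g'\ne g$ on $N$. By Lemma~\ref{valence}(b), $g$ and $g'$ each have transcendence degree one over $k$. They are independent, since otherwise $Y(g)=Y(g')$ as in Lemma~\ref{four}. Both are algebraic over $k(z)$, which has transcendence degree four. So $Y(g)\cap Y(g')$ contains a surface through $z$.

The threefold $Y(g)$ spans the hyperplane $\sum\lambda_iz_i=\sum\lambda_i|p_i|^2$. If $Y(g')$ spans the same hyperplane then, by independence, it is defined over $k$, and $N$ is affine.

Otherwise the surface is the image of a plane $\Sigma$ through $p_v$. For each $x\in\Sigma$ there is an $x'$ with $|x-p_i|^2=|x'-q_i|^2$ for all $i\in N$. The map $x\mapsto x'$ is affine, injective and isometric. By Witt's theorem we may move $q$ so that $x'=x$. Then each $q_i$ is $p_i$ or its mirror image in $\Sigma$, unless $\Sigma$ is isotropic. In that case only points of $\Sigma$ can move, and at most one does, since three real points do not span an isotropic plane.

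Reflecting $q$ if necessary, at most two points move. A pair with the same length in $g$ and $g'$ is linked in $C-v$, by independence. So Lemma~\ref{valence}(b) shows that exactly two points $1,2$ move, and that $12$ and $345$ are linked.

Hold the triangle fixed, and let $\sigma$ be an equation of $\Sigma$. Then $|x-p_i|^2-|x-q_i|^2=\gamma_i\sigma(x)$ for $i=1,2$, with $\gamma_i\neq0$. By independence such equations persist when $p$ follows the flex $u$ of $C-v$ and $q$ stays still. Differentiating gives
$$-2(\gamma_2u_1-\gamma_1u_2)=(\dot\gamma_1\gamma_2-\gamma_1\dot\gamma_2)\,\sigma .$$
If $u_1,u_2$ are proportional then both sides vanish, as $\sigma(p_v)=0$ and $p_v$ is generic. Then $N$ is pinned with $\kappa=\gamma_1/\gamma_2$.

Otherwise $\Sigma$ is the plane through $p_v$ and the line $\Lambda=\{u_1=u_2=0\}$. So the choice of triangle determines $g'$. Moreover $\Lambda\subset\Sigma$ wherever $q$ is on its own motion. Thus $q_1,q_2$ rotate about the fixed axis $\Lambda$, and by symmetry so do $p_1,p_2$.

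Finally, suppose another conjugate uses a different triangle. If it is of the form $245$, then $4$ and $5$ lie on $\Lambda$, and $\{1,2,4,5\}$ is linked, which is impossible. If it is of the form $125$, then $5$ lies on $\Lambda$, the axis is the same, and we obtain $g'$ again. \qed

Call a stress {\it elementary in $G$} if it is a sum of stresses of subgraphs of $G$ isomorphic to $K_5$ or $K_{5,5}$. The following is a converse to the folding case.

\begin{lemma}\label{fold}
Let $N$ be folding in $H$, with one degree of freedom, and let $v$ be a new vertex joined to $N$.
\begin{enumerate}
\item[(a)] The graph $\cl(H)+v$ is not globally rigid.
\item[(b)] If some stress of $H+v$ which is nonzero at $v$ is elementary in $\sat(H+v)$, then $N$ has four common neighbours in $\cl(H)$. In particular $N$ is not pinned.
\end{enumerate}
\end{lemma}

\proof Let $p(t)$ be an analytic motion of $H$ whose velocity $u$ is nontrivial on $N$.

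If $N$ is quadric, there is an affine map $M_t$ such that $Q_t(x)=|x-p_i|^2-|M_tx-p_i(t)|^2$ is the same for all $i\in N$. If $N$ is pinned, hold the triangle fixed, let $M_t$ be the identity, and define $Q_t$ using $i=1$. In both cases, a zero $x$ of $Q_t$ gives equivalent frameworks $(p,x)$ and $(p(t),M_tx)$ of $\cl(H)+v$.

Let $\Sigma_t$ be the zero set of $Q_t/t$. Then $\Sigma_0$ is the irreducible quadric $A=0$, or the plane $u_1=0$. It contains all of $N$ in the first case, and $p_1$ in the second. For small $t\ne0$ the surface $\Sigma_t$ does not contain all these points, since that would force $p(t)$ to be congruent to $p$ on $N$. So near a smooth real point of $\Sigma_0$ the surfaces $\Sigma_t$ sweep out an open set. This contains generic points, which proves (a).

The two frameworks agree on each pair determined in $H+v$ when $x$ is generic, and hence on the whole analytic family. Differentiate at $t=0$. For $x\in\Sigma_0$, the extension of $u$ to $v$ has zero strain on every edge of $\sat(H+v)$. As $u$ was arbitrary, those edges which avoid $v$ are linked in $H$.

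No four points of $N$ are linked in $H$, so the stress in (b) is nonzero on $v1$. Hence $v1$ lies in a $K_5$ or a $K_{5,5}$ of $\sat(H+v)$. Let $N'$ be the neighbours of $v$ in that subgraph.

{\it Quadric case.} Here $u_v=-B(\cdot,x)$ for $x\in\Sigma_0$. For $b\in N'$ the form $u_b-B(p_b,\cdot)$ vanishes on $\Sigma_0$, so it is zero. A $K_5$ would now force $A=0$. So we have a $K_{5,5}$, whose remaining four vertices form a set $T$, and $A$ is the smooth quadric through $N'\cup T$. It passes through no tenth vertex, and smoothness gives $N\cap T=\emptyset$. Hence $N=N'$.

{\it Pinned case.} Here $u_v=0$, so $u_b$ vanishes on $\Sigma_0$ for $b\in N'$. Every moving vertex of $N'$ therefore lies in this plane, and at most three move. In the $K_{5,5}$ case two vertices of $N'$ are at rest, so the flex of the $K_{5,4}$ is trivial. Thus for either subgraph $N'$ moves by a trivial motion. This motion fixes every $x\in\Sigma_0$, so it is zero, contradicting $u_1\ne0$. \qed

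\begin{lemma}\label{plane}
Let $\Pi$ be a two-dimensional space of motions of a five-set $N$, modulo trivial ones, on which {\rm(\ref{LQ})} imposes only one condition for generic $x$. Then one of the following holds throughout $\Pi$: $L_u=0$; or some four points have no strain among them; or a bar $12$ and a triangle $345$ have no strain and $E_{1j}=\kappa E_{2j}$ for a single $\kappa\ne0$.
\end{lemma}

\proof We have $L_uQ_{u'}=L_{u'}Q_u$ for $u,u'\in\Pi$. If $L$ is not zero on $\Pi$ it is therefore injective, and $Q_u=mL_u$ for a fixed linear form $m$. The quadratic form $\sum u_i(p_j)\nu_i\nu_j$ takes the value $Q_u(x)+cL_u(x)$ at $\nu=\mu(x)+c\lambda$. So it factors as $(\sum\pi_i\nu_i)(\sum L_u(p_i)\nu_i)$, with $\pi$ independent of $u$. Its diagonal is zero, so every $L_u$ vanishes on the support of $\pi$. This support has one or two elements, giving the last two cases. \qed

\section{Small Separators}

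Our first lemma is in the spirit of Garamv\"olgyi's gluing theorem \cite{Ga}.

\begin{lemma}\label{split}
Let a stress of $G$ be $\Omega_1+\Omega_2$, where $\Omega_i$ is a stress of the complete graph on $V_i$ and $|V_1\cap V_2|\le4$. If the non-edges of $G$ in the support of $\Omega_1$ contain no $4$-cycle, then they are determined.
\end{lemma}

\proof These non-edges lie in $S=V_1\cap V_2$. For $\phi\in K(G)$, the vector $\Omega_1\phi=-\Omega_2\phi$ is supported on $S$ and is orthogonal to the affine functions, so it is zero. Apply this to the coordinates of a conjugate $q$ and to $|p|^2-|q|^2$. By (\ref{sq}),
$$\textstyle\sum_{h\ni a}(\Omega_1)_h\,(\ell_h(p)-\ell_h(q))=0\qquad\mbox{for every }a\in S .$$
Only non-edges contribute. A graph on at most four vertices with no $4$-cycle has linearly independent edge incidence vectors, so each term is zero. \qed

\begin{lemma}\label{leaf}
A clustered graph with at least one cluster has a cluster $Y$ which shares at most four vertices with the other clusters, and whose hinges contain no $4$-cycle. Its clusters form a shellable cover.
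\end{lemma}

\proof Let there be $m$ clusters, and let $k_y,s_y$ be as in (\ref{cone}). The inequality $\val\le3|V|-6$, applied to the union of the clusters, gives
$$\textstyle\sum_yw_y\le6m-6,\qquad\mbox{where }w_y=3(k_y-1)-s_y/2 .$$
So some cluster $Y$ has $\sum_{y\in Y}w_y/k_y<6$. The term $w_y/k_y$ is $0$ if $k_y=1$ and at least $5/4$ if $k_y=2$. By (\ref{cone}) it is at least $3/2$ if $k_y\ge3$, which is the case when $y$ is on two hinges of $Y$. This proves the first claim.

In particular $Y$ has at most four hinges. Deleting its unshared vertices leaves a clustered graph with the other $m-1$ clusters, so shellability follows by induction. \qed

\begin{lemma}\label{max}
Let $G\ne K_{5,5}$ be $4$-connected and edge-maximal without being globally rigid. Then $G$ is saturated. If every stress of every induced subgraph is elementary in that subgraph, then $G$ is clustered.
\end{lemma}

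\proof Saturation follows from Theorem~\ref{known}(b). Hence a vertex adjacent to four vertices of a clique is adjacent to all of it. By Theorem~\ref{known}(d), the ends of any path as described there are adjacent.

Suppose $G$ contains $K_{5,5}$, on the set $U$. Then $G[U]$ has a further edge. This is clear if $U=V$, and otherwise a component of $G-U$ has two neighbours on one side. The side containing this edge is a clique by Lemma~\ref{four}, since $K_{5,4}$ with the edge is rigid. So $U$ is a clique, and its stresses come from copies of $K_5$.

Two clusters $X,X'$ share at most three vertices. If they share three, their union is rigid. By $4$-connectivity a path joins $X\setminus X'$ to $X'\setminus X$ with no interior vertex in the union. Its ends are adjacent, so one of the clusters is not maximal. \qed

\section{The Main Theorem}

\begin{theorem}[Stresses of Saturated Graphs]\label{structure}
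Every stress of a saturated graph is elementary in that graph.
\end{theorem}

The proof occupies Sections 5.1--5.3. Assume the theorem for graphs with fewer than $n$ vertices. Call a circuit $C$ with at most $n$ vertices {\it bad} if its stress is not elementary in $\sat(C)$. A bad circuit has exactly $n$ vertices. Since circuits span the stresses of any graph, we must show that none is bad.

The induction hypothesis has the following consequence.
\begin{equation}\label{nopin}
\mbox{\it No graph with at most $n-2$ vertices has a pinned set.}
\end{equation}
Indeed, add edges inside the set until it has one degree of freedom. A new vertex joined to it then lies in a circuit, and Lemma~\ref{fold}(b) applies.

A {\it node} is a vertex $v$ of valence five in a bad circuit $C$. We give $v$ the type which $N(v)$ has in $C-v$.

\subsection{The type of a node}

\begin{proposition}[Step 1]\label{step1}
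Let $C$ be bad.
\begin{enumerate}
\item[(a)] If $G\supseteq C$ has the same vertices and $G-y$ is rigid for some $y$, then $G$ is globally rigid.
\item[(b)] $C$ is rigid, has minimum valence five, and has at least ten nodes. Every node is folding or hinged.
\end{enumerate}
\end{proposition}

\proof The stress of $C$ cannot be split as in Lemma~\ref{split} with $V_1,V_2$ proper subsets, since both parts would be elementary by induction. So $C$ is $4$-connected: an equilibrium load on at most three vertices is resolved by the complete graph on them.

(a) If not, enlarge $G$ to an edge-maximal graph which is not globally rigid. It is saturated, and $N(y)$ is a clique by Lemma~\ref{four}. Any stress can be cleared from $y$ using copies of $K_5$. By induction and Lemma~\ref{max}, $G$ is clustered. Write the stress of $C$ as a sum of stresses on clusters, and let $\Omega_1$ be the part on the cluster $Y$ of Lemma~\ref{leaf}. The non-edges of $C$ in its support are hinges. This is a forbidden splitting.

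(b) No $N(v)$ is a clique of $\sat(C)$, as otherwise we could clear the stress from $v$. So Lemmas~\ref{valence}(b), \ref{four} and \ref{types} give the claims on valence and type. As $|E|\le3n-5$, there is a node $v$.

If $C$ is flexible, so is $C+K_{N(v)}$, by Lemma~\ref{valence}(b). Add a minimal set of edges avoiding $v$ to make it rigid. The result is not redundantly rigid, contrary to (a). Thus $|E|=3n-5$, and
\begin{equation}\label{ten}
\textstyle\sum_y(\deg y-6)=-10 .
\end{equation}
In particular there are at least ten nodes. \qed

For non-adjacent nodes $v,w$, the space $F=F(C-v-w)$ has dimension three. The flex of $C-v$ is an element of $F$ which depends on $p_w$. Let $\Pi_v\subseteq F$ be the span of these flexes as $p_w$ varies.

\begin{proposition}[Step 2]\label{step2}
Let $v$ be a node, and let $w$ denote any other node not adjacent to $v$.
\begin{enumerate}
\item[(a)] If $v$ is folding, then $N(w)$ is not linked in $C-v$. Hence $F$ embeds in the motions of $N(w)$, and $\dim\Pi_v\ge2$.
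\item[(b)] If $v$ is quadric, then $\Pi_v$ is a plane containing $\Pi_w$, and $w$ is folding.
\item[(c)] $N(v)$ does not have four common neighbours in $\cl(C-v)$.
\item[(d)] If $v$ is quadric, no neighbour of $v$ is a node.
\end{enumerate}
\end{proposition}

\proof (a) Otherwise $\cl(C-v)+v$ stays rigid when $w$ is deleted, contradicting Step 1(a) and Lemma~\ref{fold}(a). An element of $F$ trivial on $N(w)$ would extend to the flex of $C-v$. An element which extends for all $p_w$ is trivial on $N(w)$.

(b) The map $u\mapsto L_u$ for $N(v)$ vanishes on $\Pi_v$. It does not vanish on $F$, since $v$ imposes two conditions on $F$. So its kernel is the plane $\Pi_v$, and the condition $L_u(p_v)=0$ says that $u\in\Pi_v$. Thus $\Pi_w\subseteq\Pi_v$.

The node $w$ imposes one condition on $\Pi_v$, so Lemma~\ref{plane} applies to $N(w)$. The second case is excluded by Lemma~\ref{valence}(b). In the third, $d\kappa=0$ on $\Pi_v$ by (R2), because $\Pi_v$ is tangent to the level surfaces of $(\lambda,\sum\lambda_i|p_i|^2)$ for $N(v)$.

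(c) Suppose $T$ is a set of four such neighbours. Then $v$ is quadric, and its quadric depends only on $N(v)\cup T$. If there is a node $w$ outside $N(v)\cup T\cup\{v\}$, it is folding by (b). By (a), $\Pi_v$ then embeds in the motions of $N(v)$, so the quadric varies with $p_w$, a contradiction.

So these ten vertices are nodes. No cluster of $\cl(C-v)$ contains two vertices of $N(v)$. By Lemma~\ref{valence}(a), the five edges from each $t\in T$ to $N(v)$ are free, as otherwise $\deg t\ge7$. Hence $C=K_{5,5}$, which is not bad.

(d) Suppose $a\in N=N(v)$ is a node. For $u$ in the plane $F(C-v-a)$, define $B$ and $A$ from the four-set $N-a$, and put
\begin{equation}\label{y}
y_b(u)=u_b+B(\cdot,p_b).
\end{equation}
With $a$ placed at $x$, the flex $u(x)$ of $C-v$ has $u_a=B(x,\cdot)$. So $A(x)=0$, and $y_b(x)=0$ for the four neighbours $b\ne v$ of $a$. The first equation shows that $u(x)$ varies. A generic $u$ therefore equals $u(x)$ for a surface of points $x$, lying in an irreducible quadric. Hence $y_b=0$, and each $b$ is linked to all of $N$.

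By (c), some $b$ lies in $N$, and is a singular point of $A$. An irreducible quadric has only one singular point. So $A$ is a cone over a conic through six generic points, which is impossible. \qed

\begin{proposition}[Step 3]
If a bad circuit exists, then there is one with no hinged node.
\end{proposition}

\proof Suppose every bad circuit has a hinged node. By Step 2(b,d), none has a quadric node. Let $z$ be hinged in $C$. By Step 1(a), $C+K_{N(z)}$ is globally rigid, so the field of all squared distances has degree two over $k(C)$. Let $q$ be a conjugate not congruent to $p$. The edges of $G=\sat(C)$ are the pairs with equal lengths in $p$ and $q$.

Every node $y$ forms a $K_4$ of $G$ with three of its neighbours. For a hinged node this is Lemma~\ref{types}. For a pinned node, Lemma~\ref{fold}(a) shows that $\cl(C-y)+y$ has the same field as $C$. The same applies to every bad circuit in $G$, since its field also has index two.

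Colour each $K_4$ of $G$ by the sign of $\mathrm{vol}_q/\mathrm{vol}_p$. Let $Z,Z'$ have the same colour. Then $\mathrm{vol}(Z')/\mathrm{vol}(Z)\in k(G)$, so the ratio of their Gram determinants is a square in $k(G)$. Restrict this identity to the linear space of Theorem~\ref{known}(c). There each determinant is an irreducible cubic in six independent linear forms, so the two are proportional.

Consequently, if $\phi\in K(G)$ vanishes on $Z$, then $Z'$ is flat in every framework whose coordinates are $\phi$ and two affine functions. So $\phi$ is constant on $Z'$. Move $q$ to agree with $p$ on $Z$. Then $q-p$ and $|q|^2-|p|^2$ are both constant on $Z'$, which forces $q=p$ on $Z'$. Thus the vertices of the tetrahedra of each colour form a clique of $G$. Call these $Z_+$ and $Z_-$. They share $s\le3$ vertices.

Choose a node $v\in Z_+\setminus Z_-$, exchanging the colours if necessary. Extend isostatic graphs on $Z_+-v$ and $Z_-$, agreeing on the intersection, to a basis of $G-v$, and add the five edges of $C$ at $v$. By Step 1(a), $G-v$ has the same flex as $C-v$. So the resulting graph contains a circuit $C'$ whose stress differs from that of $C$ by a stress of $G-v$. Hence $C'$ is bad, and is the whole graph. It is isostatic on each nonempty $Z_\pm$.

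Each $y\in Z_\pm$ has at least two edges of $C'$ leaving that clique, as otherwise $G-y$ would be rigid. Put $b=|Z_+|+|Z_-|\ge10$. If both cliques are nonempty, then in $C'$
$$\sum_{y\in Z_+\cup Z_-}(\deg y-6)\ge2\Big(3b-12-\binom s2\Big)+2(b-2s)-6(b-s)\ge2b-24 .$$
With one clique the bound is $2b-12$. All nodes of $C'$ lie in $Z_+\cup Z_-$, so this contradicts (\ref{ten}). \qed

\begin{proposition}[Step 4]
In a bad circuit with no hinged node, every node is quadric.
\end{proposition}

\proof Let $v$ be pinned and let $w$ be a non-adjacent node. By Step 2(a), $F$ embeds in the motions of $N(v)$ and of $N(w)$. Put $H=C-v-w+\{12,34,35,45\}$, so that $\Pi_v\subseteq F(H)\subseteq F$, and hold the triangle fixed.

On $\Pi_v$ we have $u_1(p_2)=0$. If this holds on all of $F(H)$, then the form $(p_2-p_1)\cdot dp_1$ vanishes on the motions of $H$. Its exterior derivative gives, for the velocity vectors,
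\begin{equation}\label{skew}
u_1\cdot u_2'-u_2\cdot u_1'=0\qquad(u,u'\in F(H)).
\end{equation}
The left side is a nondegenerate skew form on the pairs of vectors perpendicular to the bar, so in that event $\dim F(H)\le2$. It follows that $\Pi_v$ is a plane. So is $\Pi_w$, by the same argument or by Step 2(b).

Suppose $F(H)=\Pi_v$. For the flexes given by two nearby positions of $w$, equation (\ref{skew}) reads $(\kappa-\kappa')u_2\cdot u_2'=0$. So $\kappa$ does not depend on $p_w$, and $N(v)$ is pinned in $H$, contrary to (\ref{nopin}).

Hence $F(H)=F$. The conditions $u_1(p_v)=u_2(p_v)=0$ imposed by $v$ have rank one on $\Pi_w$. By (R1), $u_1$ and $u_2$ have a constant ratio on $\Pi_w$, so $u_1(p_2)=0$ there. As this cannot hold on all of $F$, we get $\Pi_w=\Pi_v$. Again $\kappa$ does not depend on $p_w$, and $d\kappa=0$ on $\Pi_v$.

If $E_{1j}\ne\kappa E_{2j}$ on $F$ for some $j$, then $H+1j+2j$ has a nonzero space of flexes inside $\Pi_v$, so $N(v)$ is pinned in it. Otherwise $N(v)$ is pinned in $H$, by (R2). Both contradict (\ref{nopin}). \qed

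From now on we consider only bad circuits with a quadric node. By Steps 2 and 4, all their nodes are quadric and pairwise non-adjacent. For any two nodes, $\Pi_v=\Pi_w$; call this plane $\Pi$. A pair avoiding $v$ and $w$ is linked in $C-v$ exactly when it has no strain on $\Pi$, and the same is true for $C-w$.

\subsection{Copying nodes}

A {\it class} is a maximal set of nodes with the same neighbourhood. A {\it twin} of a node $v$ is a vertex of $C-v$ outside $N(v)$ which is linked to all of $N(v)$ in $C-v$. By Step 2(c), $v$ has at most three twins. If it has three, we call $v$ and its class {\it full}. The next argument is modelled on Zykov symmetrization.

\begin{proposition}[Step 5]
If a bad circuit exists, then there is one with at most one class which is not full.
\end{proposition}

\proof Let $v$ be a node which is not full, and let $w$ be in another class. Replace $w$ by a new vertex $v'$ joined to $N(v)$. The graph $H=C-v-w+v'$ is independent, and its flex lies in $\Pi$, so $N(v)$ is affine in $H$.

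Suppose $N(v)$ has four common neighbours in $\cl(H)$. Three of them differ from $v'$. Their pairs with $N(v)$ have no strain for any position of $v'$, hence none on $\Pi$, and $v$ is full. This is excluded, so by Lemma~\ref{fold}(b) the circuit in $H+v$ is bad. By Step 1 it is all of $H+v$. Every node other than $w$ remains a node, with the same neighbours.

Choose $C$ with as many nodes as possible, and then with the largest sum of squared class sizes. If two classes were not full, moving a node from the smaller to the larger would contradict this choice. \qed

Fix a full node $v$, with $N=N(v)$, and let $T$ consist of $v$ and its twins. Call the vertices of $T$ which are not nodes the {\it anchors} of the class. By Step 2(c) and Lemma~\ref{fold}(b), any basis of $\cl(C-v)$, together with the edges at $v$, is again a bad circuit in which $v$ is full. We refer to this as {\it changing the basis}.

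\begin{proposition}[Step 6]\label{step6}
Let $v$ be full.
\begin{enumerate}
\item[(a)] No pair inside $N$ or inside $T-v$ is linked in $C-v$. The quadric of the flex of $C-v$ contains no line defined over $\Q(p)$.
\item[(b)] If $w$ is in another full class, then $|N\cap N(w)|\le2$.
\item[(c)] The nodes in $T$ form the class of $v$. Every anchor has valence at least seven.
\item[(d)] If the class has at least three nodes, no vertex of $N$ has valence six. If it has two nodes, at most one does.
\end{enumerate}
\end{proposition}

\proof (a) Take a node $w\notin T$. The plane $\Pi$ maps isomorphically to the pencil of quadrics through the eight points $N\cup(T-v)$. No line through two of these points lies on every member, which gives the first claim.

The discriminant of this pencil is a binary quartic $f$ with distinct roots. Let $A_1,A_2$ be the quadrics on $N(w)$ of a basis of $\Pi$. The quadric of $C-v$ on $N$ has discriminant $f(A_2(p_w),-A_1(p_w))$. As a polynomial in $p_w$, this is a product of four distinct members of a pencil whose general member is irreducible. They are pairwise coprime and not all squares, so the product is not a square. But a smooth quadric containing a rational line has square discriminant.

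We note that a twin $t$ has its five edges to $N$ in distinct clusters or free edges of $\cl(C-v)$. If $\deg t\le6$, Lemma~\ref{valence}(a) shows that $t$ is in no cluster. So all its edges are free. This proves the first claim of (c).

(b) Suppose three vertices are common. For $u\in\Pi$, the quadrics on $N$ and on $N(w)$ cut their plane in the same conic, which is given by the three strains. The pencil of conics cut by quadrics through eight generic points, three of them in the plane, depends on each of the other five. (The quadrics through seven of them map isomorphically to the conics through the three, and the eighth point selects the pencil.) So the two eight-sets coincide. By (a), the pairs in this set with no strain on $\Pi$ form a $K_{5,3}$, so $N=N(w)$.

(c) Suppose an anchor $t$ has neighbours $N\cup\{b\}$. Change the basis to contain all edges between $N$ and $T$; the edges at $t$ are unaffected. Take a node $w\notin T\cup\{b\}$. The space $F(C-w-t)$ has dimension four. On it $L_u$ vanishes at the three points $T-t$, so it has rank at most one. With $t$ placed at $x$, the conditions for extending $u$ to $t$ are
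$$L_u=0,\qquad A(x)=0,\qquad u_b(x)-B(p_b,x)=0 .$$
These are independent, so $F_2=\ker L$ has dimension three.

Let $F_1\subseteq F_2$ be spanned by the flexes $u(x)$ of $C-w$. They are affine on $N(w)$. If $F_1=F_2$, then $N(w)$ is affine in $C-w-tb$, and $C-tb$ is dependent, which is false. By Step 2(a), the quadric of $u(x)$ on $N$ is the smooth quadric through $N\cup T$, and it varies with $x$. So $F_1$ maps isomorphically to the pencil through $N\cup(T-t)$.

A generic $u\in F_1$ equals $u(x)$ for generic $x$ on its quadric. Hence $u_b=B(p_b,\cdot)$ on $F_1$, and $b$ lies on the whole pencil. So $b\in T-t$, and $b$ is a singular point of every member, a contradiction.

(d) Suppose $a\in N$ has valence six, and so does $a'\in N$ in the case of two nodes. Change the basis: start with the edges between $T-v$ and the other vertices of $N$, extend to a basis on all vertices except $a,a'$, and then add these one at a time, taking their edges to $T-v$ first. Their total valence does not increase, so by Step 2(d) each is still six. The nodes of the class remain nodes. Thus $a$ has neighbours $T\cup\{b,b'\}$, with $b,b'\notin N$ by (a).

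Let $T_0$ be a set of $j$ nodes of the class, including $v$, where $j=3$ or $j=2$ in the two cases. Put $R=C-T_0-a$, so that $\dim F(R)=j+2$. For $u\in F(R)$ define $B$ from $N-a$, and $y_b,y_{b'}$ by (\ref{y}). Extend $u$ by the forms $u_a=B(p_a,\cdot)$ and $u_t=-B(\cdot,p_t)$ for $t\in T_0$.

The stress $\Omega$ of $C$ satisfies $\sum_{i,k}\Omega_{ik}u_i(p_k)=0$ for any linear forms $u_i$. Its row at each node of $T_0$ is a multiple of $\lambda$, with zero diagonal entry, because $N$ is affine. Hence
$$\Omega_{ab}\,y_b(p_a)+\Omega_{ab'}\,y_{b'}(p_a)+\Omega_{aa}A(p_a)=0\qquad\mbox{on }F(R).$$
This is an identity in $p_a$, and $F(R)$ does not depend on $p_a$. Take $u$ to be the flex of $C-v$. If $\Omega_{aa}\ne0$, then $A$ vanishes on the linear space $y_b=y_{b'}=0$, which passes through $p_a$. This contradicts (a), so $\Omega_{aa}=0$.

The forms $y_b,y_{b'}$ do not vanish on a common hyperplane of $F(R)$. On such a hyperplane, of dimension $j+1$, the quadric $A$ would pass through $10-j$ generic points. So some nonzero element would have $A=0$, and would extend to a flex of $C$. By (R1) and (R2), the ratio $\kappa=-\Omega_{ab'}/\Omega_{ab}$ does not depend on $p_a$, and
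\begin{equation}\label{kappa}
E_{bi}=\kappa E_{b'i}\quad(i\in N-a),\qquad d\kappa=0\qquad\mbox{on }F(R).
\end{equation}

{\it The case $j=3$.} Let $T\setminus T_0=\{t\}$. For $k\in N-a$, add to $R$ the edge $bb'$ and the triangle on $N-a-k$. A nonzero flex $u^k$ remains. By (\ref{nopin}) and (\ref{kappa}) we may take it to vanish on this bar and triangle, and hence at $t$. It moves $k$, since otherwise it would extend to a flex of $C$.

For $l\ne k$, some nonzero combination of $u^k$ and $u^l$ has no strain on $kl$. It fixes $b,b',t$ and moves $k$ or $l$. So the bar $bb'$ and the triangle $tkl$ form a pinned set in $R+\{bb',bt,b't,kl\}$, contrary to (\ref{nopin}).

{\it The case $j=2$.} Let $T_0=\{v,v'\}$, and let $c,c',\kappa'$ play the roles of $b,b',\kappa$ for $a'$. As $\Omega_{aa}=0$, the row of $a$ is a dependency among the six points $T\cup\{b,b'\}$. So $\kappa$ and $\Omega_{av}/\Omega_{av'}$ determine each other, given these six points. The same holds for $a'$, and $\Omega_{av}/\Omega_{av'}=\Omega_{a'v}/\Omega_{a'v'}$. Hence $\kappa$ and $\kappa'$ depend on neither $p_a$ nor $p_{a'}$.

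Put $R'=R-a'$ and $I=N-a-a'$. Then $F(R)$ is a hyperplane in the five-dimensional space $F(R')$. It varies with $p_{a'}$, since the two neighbours of $a'$ in $T\setminus T_0$ are not linked. So (\ref{kappa}) holds on $F(R')$ for $i\in I$, and so does its analogue for $c,c',\kappa'$.

Add to $R'$ the triangle on $I$ and the edge $bb'$. A nonzero flex $u$ remains. By (\ref{nopin}) we may take it to vanish on $I\cup\{b,b'\}$, and hence on $T\setminus T_0$. Extend it by zero and pair it with $\Omega$. This gives $(u_c-\kappa'u_{c'})(p_{a'})=0$ for generic $p_{a'}$. So $u_c=\kappa'u_{c'}$, and $cc'$ has no strain. By (\ref{nopin}) for the bar $cc'$, $u$ also vanishes at $c$ and $c'$. It is then a nontrivial flex of $C$, a contradiction. \qed

\subsection{Counting valences}

Take $C$ as in Step 5. Give each vertex the charge $\deg y-6$. Call a node in a full class a {\it client}, and a {\it $j$-client} if its class has $j$ nodes. At most three nodes are not clients. We move charge so that every other vertex ends nonnegative, contradicting (\ref{ten}).

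Fix a client $v$, and apply Lemma~\ref{valence}(a) to $C-v$, counting the edges at $v$ as free. For each full class, the graph $\cl(C-v)+v$ contains its $K_{N,T}$, and has no edge inside $N$ or inside $T$. This follows from Step 6(a), and for the other classes from Step 2(a), since their $K_{5,4}$ flexes nontrivially. So a cluster contains at most one vertex from each of $N$ and $T$. The values of $c_k$ now give the following.
\begin{enumerate}
\item[(i)] All edges at clients are free.
\item[(ii)] An anchor of valence seven is adjacent to at most two clients.
\item[(iii)] A {\it double} anchor, one belonging to two classes, has valence at least eight. Indeed, it has eight neighbours in the two sets $N$ by Step 6(b), at most two in each cluster.
\item[(iv)] A vertex of valence six adjacent to a $1$-client lies in at most one cluster. If it lies in one, its three free edges go to this client and to two anchors.
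\item[(v)] A vertex of valence seven adjacent to five or more clients lies in no cluster.
\end{enumerate}
Charge moves along the edges of $C$, by these rules.
\begin{itemize}
\item A vertex of valence at least eight sends $1/4$ to every neighbour.
\item A vertex of valence seven sends $1/4$ to each adjacent $2$-client, and $1/5$ to each other adjacent client. If it is an anchor, it also sends $1/10$ to each remaining neighbour.
\item A vertex of valence six sends $1/5$ to each adjacent $1$-client.
\end{itemize}
By Steps 2(d) and 6(d), every client receives at least $1$. Vertices of valence at least eight stay nonnegative, and by (ii) so do anchors of valence seven.

Any other vertex of valence seven can send more than $1$ only if it is adjacent to at least five clients. By (v), it is then adjacent in $C$ to the whole of two different sets $T$. These must meet, in a double anchor, which sends it $1/4$. With five clients it sends at most $5/4$. With six, it has only one other neighbour, so their classes have at least three nodes and it sends $6/5$.

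Finally, let a vertex of valence six be adjacent to $d\ge1$ of the $1$-clients. If $d=1$, it receives at least $2/10$ from anchors, by (iv). If $d\ge2$, it lies in no cluster, and each of the $d$ classes has three anchors among its other $6-d$ neighbours. So $d\le3$, at least $d$ of its neighbours are double anchors, and it receives at least $d/4$.

The total charge is therefore at least $-3$. This contradiction proves Theorem~\ref{structure}. \qed

\subsection{Main Result}

\begin{theorem}[Global Rigidity in $3$-Space]\label{main}
A graph $G$ with at least five vertices is generically globally rigid in $\R^3$ if and only if it is $4$-connected, it is not $K_{5,5}$, and it has no tight cover.
\end{theorem}

\proof The first two conditions are necessary by \cite{He,Co91}. Let $\X$ be a tight cover with $m$ members, and put $n=|V|$. Complete the members to cliques, obtaining $G^+$. We show that $G^+$ is not globally rigid, and may assume that it is rigid.

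Then (\ref{val}) shows that the $S_X$ span all stresses. So $K(G^+)$ contains every function which is affine on each member, and
$$\textstyle\dim K(G^+)\ge n-\sum_X(|X|-4).$$
If $m\le1$ this is at least five. If $m\ge2$, shellability gives $\sum(d(h)-1)\le4(m-1)$. Tightness then gives $\sum(|X|-4)\le n-4-\frac23(m-1)$. So again $\dim K(G^+)\ge5$, and Theorem~\ref{known}(b) applies.

Conversely, let $G\ne K_{5,5}$ be $4$-connected and not globally rigid. Enlarge it to an edge-maximal graph $G^+$ which is not globally rigid. If $G^+=K_{5,5}$, the empty cover is tight for $G$. Otherwise $G^+$ is clustered, by Lemma~\ref{max} and Theorem~\ref{structure}. Its clusters are proper subsets of $V$, they are shellable by Lemma~\ref{leaf}, and their value is at most $3n-6$. \qed

\begin{corollary}\label{five}
Let $G\ne K_{5,5}$ be $5$-connected, with every edge in a circuit. Then $G$ is generically globally rigid in $\R^3$.
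\end{corollary}

\proof If not, take $G^+$ as above. Every edge of $G$ carries a stress, so it lies in a cluster. The at most four shared vertices of the cluster $Y$ in Lemma~\ref{leaf} then separate the rest of $Y$ from $V\setminus Y$. \qed

\section{Block and Hole Polyhedra}

As in \cite{FW}, a {\it base polyhedron} comes from a $3$-connected planar graph. Some faces are holes, some are blocks carrying a rigid graph, and the remaining {\it surface faces} are triangulated. An {\it expansion} subdivides edges between surface faces, adds vertices inside these faces, and triangulates them again. We assume that the base has at least five vertices.

\begin{theorem}[Global Rigidity of Polyhedra]
A block and hole polyhedron, base or expanded, is generically globally rigid if and only if it is $4$-connected and has no tight cover. A $5$-connected one is generically globally rigid if and only if it is redundantly rigid.
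\end{theorem}

\proof The graph $K_{5,5}$ is not planar, and a rigid subgraph of it with three or more vertices uses all ten. No face of a $3$-connected planar graph contains all its vertices, so $K_{5,5}$ is not a polyhedron. Apply Theorem~\ref{main} and Corollary~\ref{five}. \qed

Five cannot be replaced by four. A ring of six complete blocks, each with at least five vertices, is $4$-connected and redundantly rigid \cite{JKT}, but its blocks form a tight cover.

For completeness we add the direct analogue of the main theorem of \cite{FW}. Its proof combines their contraction sequence with \cite{Cr,JT,JV}.

\begin{theorem}[Global Rigidity of Expanded Polyhedra]
Suppose a base polyhedron is generically globally rigid for all triangulations of its surface faces. Then an expansion is generically globally rigid if and only if it is $4$-connected.
\end{theorem}

\proof By \cite[\S4.3]{FW}, the expansion is reached from a triangulated base by vertex splits in the surface, through other expansions. A base vertex on no block of size at least four has four or more base edges, as otherwise some triangulation leaves it with valence three. So in an expansion, three vertices cannot separate such a vertex from all the other base vertices.

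A {\it pocket} is a triangulated part of the surface, bounded by a $3$-cycle, with no base vertex inside. We show that at each stage, deleting the interiors of some pockets leaves a globally rigid {\it core}. This suffices, since in a $4$-connected graph those interiors are empty.

Split $z$ into $u,v$ along the edges $zx,zy$. If $z$ is inside a pocket, or both edges enter the same pocket, that pocket grows. Otherwise each pocket entered by these edges becomes a chordless triangulated quadrilateral with side $uv$. Replacing each quadrilateral by a diagonal gives a vertex split of the core.

The valences of $u$ and $v$ in this split sum to at least eight, and changing a diagonal alters each by one. Suppose no choice gives both at least four. Then one of them, say $u$, has valence three even when it receives all the diagonals. By the first paragraph $u$ is not a base vertex, so it lies in a new pocket and the core is unchanged.

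Otherwise some choice is globally rigid, by \cite{Cr}. Restore the quadrilaterals one at a time, treating separating triangles inside them as pockets. Deleting the diagonal leaves a rigid graph. So by Theorem~\ref{known}(d) we may add both diagonals to the restored graph without affecting its global rigidity. The quadrilateral with both diagonals is a $4$-connected braced triangulation, which is globally rigid by \cite{JT}. It shares four vertices with the previous graph, so their union is globally rigid. \qed

\section{Further Work}

A tight cover certifies that a graph is not globally rigid. The rank in $3$-space can now be computed in deterministic polynomial time \cite{Alg}, and it is natural to ask the same for finding a tight cover. We have not given such an algorithm.

For polyhedra, it would also be useful to restate the cover condition in terms of cycles on the sphere, in the manner of the cut cycles of \cite{FW} and the girth inequalities of \cite{CKP}.

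\end{document}
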